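\documentclass[12pt]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\stab}{stab}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\vol}{vol}
\newcommand{\K}{\mathcal K}
\newcommand{\CF}{\mathcal C}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fa}{\mathfrak a}
\newcommand{\GG}{\mathfrak G}
\newcommand{\tG}{\widetilde{\mathfrak G}}
\newcommand{\bP}{\mathbf P}
\newcommand{\bC}{\mathbf C}
\newcommand{\inv}{^{-1}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

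\title[Supercuspidal characters at arbitrary elements]{Supercuspidal characters at arbitrary elements of reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compute the character of every supercuspidal representation arising from Yu's construction at every regular semisimple element, tame or wild. There is no compactness condition, and no restriction on the local field beyond what is needed to construct the representation. The character is a sum over fixed points. Each term is a product of a depth-zero character value, the linear characters in the datum, quadratic Gauss sums, and the inverse square root of a cardinality. The formula has a version in residual characteristic $2$. In an explicit range, it collapses to a closed formula in terms of the character of a depth-zero supercuspidal representation. An example shows that the known formulas for tame elements do not carry over to wild ones.
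\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

\subsection{History}
Let $G$ be a connected reductive group over a non-Archimedean local field $F$ of residual characteristic $p$, split over a tame extension. For odd $p$, Yu \cite{Yu1} constructs a supercuspidal representation $\pi$ of $G$ from twisted Levi subgroups $G^0\subsetneq\dots\subsetneq G^d=G$, characters $\phi_i$ of depths $r_i$, and a depth-zero datum for $G^0$. We are concerned with its character $\Theta_\pi$.

Adler and Spice \cite[Theorem 7.1]{AS} computed $\Theta_\pi(\gamma)$ under restrictions of three kinds. The group $G^{d-1}$ must be compact modulo $Z(G)$. The element $\gamma$ must have a normal approximation, and in particular a factorization $\gamma_{<r}\gamma_{\ge r}$ with $\gamma_{<r}$ in a tame torus. Finally, the group and the datum must satisfy hypotheses that can fail for small $p$.

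The roots of unity in their formula were reinterpreted by DeBacker and Spice \cite{DS} and by Kaletha \cite{Ka}. Spice \cite{Sp1,Sp2} removed the compactness condition, by means of asymptotic expansions about tame elements. His are the most general formulas available. They require an exponential-type map and further hypotheses, which hold when $p$ is large. Fintzen, Kaletha, and Spice \cite{FKS} made them explicit for non-singular representations. Fewer hypotheses are needed at very regular or topologically semisimple elements \cite{Ka,CO1,FK}. For unramified tori, the related characters of parahoric subgroups have been studied geometrically in \cite{BC,CO2}.

When $p$ divides the order of the Weyl group, there can be open sets of elements with no tame head $\gamma_{<r}$. An example is a uniformizer of a totally ramified extension of degree $n$, viewed in $\mathrm{GL}_n$, with $p\mid n$. As far as we know, no general formula has been given at such elements. Here we remove all three kinds of restriction at once.

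\subsection{Outline of this paper}
We never factor $\gamma$, and we use no structure theory for its centralizer. Instead we use the connected center of $G^{d-1}$, which is always tame. Its action on the Moy--Prasad quotients of $G$ shows that $G^{d-1}$ controls conjugacy in those quotients (Proposition \ref{fusion}).

After fixing notation in \S\S1--2, we prove this in \S3. In \S4, we combine it with a count of irreducible representations to find the support of the character of a partially induced representation $\sigma$. In \S5, we compute that character at every element (Proposition \ref{onestep}).

The main result is Theorem \ref{main}. Let $x$ be the point of the building in Yu's datum, $\rho_0$ the depth-zero representation of $\stab_{G^0}(\bar x)$, and
\[
D=\stab_{G^0}(\bar x)\,G^1_{x,r_0}\cdots G^d_{x,r_{d-1}}.
\]
The depths here are twice those in Yu's inducing subgroup. The theorem says that, for every regular semisimple $\gamma$,
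\[
\Theta_\pi(\gamma)=\sum_{\substack{g\in G/D\\ \delta=g\inv\gamma g\in D}}
\theta_{\rho_0}(\delta_0)\prod_{i=0}^d\hat\phi_i(\delta)\prod_{i=0}^{d-1}\overline{\psi_i(\delta_i)}^{\,-1}.
\]
Here $\delta_i$ is the component of $\delta$ in $G^i$, and $\psi_i(\delta_i)$ is an explicit fourth root of unity times the square root of a number of fixed points. If $\gamma$ is not elliptic, then the sum is taken over any sufficiently large ball. For good $p$, each $\psi_i$ is, up to a known sign, a single Gauss integral on the Lie algebra (Proposition \ref{linear}).

In \S7, we show that, if the discriminant of $\gamma$ has valuation less than $2r_{d-1}$, then $\Theta_\pi(\gamma)$ is given by a closed formula in terms of a character of $G^{d-1}$ (Theorem \ref{closed}). This holds for every odd $p$, and for wild $\gamma$.

\subsection{Future goals}
Two things are not done here. First, for tame elements, \cite{AS,Sp2} organize the character into Fourier transforms of orbital integrals on the subgroup whose roots satisfy $\ord(\alpha(\gamma)-1)\ge r$. We do not regroup our sum in this way. Example \ref{wild} shows that this recipe gives the wrong answer at wild elements, and it would be interesting to find a substitute.

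Second, for $p=2$ our formula is expressed through the character of the inducing representation on $\stab_{G^0}(\bar x)$, which depends on choices and which we do not evaluate. Nor do we treat those representations of Fintzen and Schwein \cite{FS} that are induced from a group larger than Yu's.

\subsection{Acknowledgements}
The plan of inducing first to $\stab_{G^{d-1}}(\bar x)G_{x,0+}$, and of recognizing commutator sums as Gauss sums, comes from \cite{AS}. The interpretation of such sums as Weil indices is due to Waldspurger \cite{Wa} and Spice \cite{Sp1}. Proposition \ref{fusion} is a form of Glauberman's lemma on coprime actions \cite{Gl}. Proposition \ref{onestep} is modelled on results of Howe \cite{Ho} and Isaacs \cite{Is} for Heisenberg groups; see also \cite{La}. The truncated exponential in \S5.3 is a familiar device; compare \cite[\S5]{Se}.

\section{Notation and preliminaries}

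\subsection{Fields and groups}
The field $F$ has valuation $\ord$ and residue field $\ff$. Its characteristic and residual characteristic are arbitrary unless we say otherwise. Fix a character $\Lambda$ of $F$ that is trivial on the maximal ideal and non-trivial on the ring of integers. We also regard $\Lambda$ as a character of $\ff$.

We use the same letter for an $F$-group and its group of $F$-points. We write $\gamma^g=g\inv\gamma g$, and $\gamma Z=\Ad(\gamma)Z$ for $Z\in\fg$. The discriminant $D_G(\gamma)$ is the coefficient of $T^{\operatorname{rk}G}$ in $\det(T+1-\Ad\gamma)$.

\subsection{Buildings and filtrations}
A point $x$ of the building is fixed throughout. Its image in the reduced building is $\bar x$, and $\K=\stab_G(\bar x)$. We drop $x$ from the notation for Moy--Prasad filtrations, writing $G_t$, $\fg_t$, and $\fg_{t:t+}=\fg_t/\fg_{t+}$. For a tame twisted Levi subgroup $G'$ whose building contains $x$, the group $(G',G)_{(a,b)}$ has depth $a$ along $G'$ and depth $b$ along the other roots.

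We use freely the properties of these groups in \cite[\S\S1--2]{Yu1}, namely the Moy--Prasad isomorphisms, product decompositions, and the vanishing of their Galois cohomology for tame extensions.

\subsection{Representations and characters}
The character of a finite-dimensional representation $\rho$ is $\theta_\rho$, and a dot denotes extension by zero. We need Harish-Chandra's integral formula \cite[Theorem 12 and Lemma 23]{HC} in the following form. For its validity in positive characteristic, see the proof of \cite[Theorem 6.4]{AS}.

\begin{lemma}\label{hc}
Let $\tau$ be a representation of $\K$ whose compact induction $\pi$ to $G$ is irreducible. Let $\gamma\in G$ be regular semisimple, and $\mathcal U$ a compact open subgroup of $G$. Then $\Theta_\pi(\gamma)=\sum_{g\in\Omega}\dot\theta_\tau(\gamma^g)$ for every sufficiently large, finite, $\mathcal U$-stable subset $\Omega$ of $G/\K$.
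\end{lemma}

We write $\sum'$ for a sum over those cosets, of a finite-index subgroup of $\K$, whose representatives $g$ have $g\bar x$ in a ball of the reduced building. A formula containing $\sum'$ is asserted for any center and all sufficiently large radii. An elliptic regular element fixes only finitely many cosets, so the truncation can then be ignored.

\section{Review of Yu's construction}

Fix a tame twisted Levi sequence $G^0\subsetneq\dots\subsetneq G^d=G$, with $Z(G^0)/Z(G)$ anisotropic and $x$ in the building of $G^0$. Fix numbers $0<r_0<\dots<r_{d-1}$, and characters $\phi_i$ of $G^i$ for $0\le i\le d$.

For $i<d$, the character $\phi_i$ is generic of depth $r_i$. Thus it is trivial on $G^i_{r_i+}$, and is given on $G^i_{r_i}$ by $\Lambda\circ X_i$. Here $X_i\in\fg^{i*}_{-r_i}$ is fixed by the algebraic group $G^i$, and $\ord X_i(d\alpha^\vee(1))=-r_i$ for the roots $\alpha$ of $G^{i+1}$ outside $G^i$. Yu's further condition \textbf{GE2} matters to us only because it is used to prove irreducibility.

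Put $s_i=r_i/2$ and $\K^i=\stab_{G^i}(\bar x)$, and
\[
K^i=\K^0G^1_{s_0}\cdots G^i_{s_{i-1}},\qquad K=K^d,\qquad
K_+=G^0_{0+}G^1_{s_0+}\cdots G^d_{s_{d-1}+}.
\]
For $i<d$, let $\hat\phi_i$ be the character of $\K^iG_{s_i+}$ that equals $\phi_i$ on $\K^i$ and is trivial on $(G^i,G)_{(r_i+,s_i+)}$. Put $\hat\phi_d=\phi_d$ and $\Phi=\prod_{i=0}^d\hat\phi_i$.

\begin{defn}
A finite-dimensional smooth representation $\rho$ of $K$ is \emph{of type $\Phi$} if $K_+$ acts on it through $\Phi$. We then put $\tau=\Ind_K^{\K}\rho$, and let $\pi$ be the compact induction of $\rho$ to $G$.
\end{defn}

Yu's representations are of this kind \cite[\S4]{Yu1}. For them, $p$ is odd, $\bar x$ is a vertex for $G^0$, and one is given an irreducible cuspidal representation $\rho_0$ of $\K^0/G^0_{0+}$. Put $J^{i+1}=(G^i,G^{i+1})_{(r_i,s_i)}$. The quotient $V_i=J^{i+1}/(G^i,G^{i+1})_{(r_i,s_i+)}$ is a symplectic space. There is a Heisenberg--Weil representation $\tilde\phi_i$ of $\K^i\ltimes J^{i+1}$, on which $\K^i$ acts through the Weil representation of $\mathrm{Sp}(V_i)$. One defines $\rho^0=\rho_0\otimes\phi_0$ and
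\begin{equation}\label{yu}
\rho^{i+1}(kj)=\phi_{i+1}(kj)\,\rho^i(k)\otimes\tilde\phi_i(k\ltimes j)\qquad(k\in K^i,\ j\in J^{i+1}),
\end{equation}
and takes $\rho=\rho^d$. Then $\pi$ is irreducible \cite{Yu1,Fi}. We call this \emph{Yu's case}, and put $\tau_i=\Ind_{K^i}^{\K^i}\rho^i$.

As in \cite{AS}, when $d>0$ we write $G'=G^{d-1}$, $\K'=\K^{d-1}$, and $J=J^d$, and we omit the subscript $d-1$ from $r,s,\phi,\hat\phi,\tilde\phi,X$, and $V$. For $0<t\le s$, put
\begin{gather*}
P_t=\K'G_t,\qquad M_t=(G',G)_{(r,r-t)},\\
M_t^+=(G',G)_{(r,(r-t)+)},\qquad M^0_t=(G',G)_{(r+,(r-t)+)}.
\end{gather*}
The last three groups are normal in $P_t$. We have $M_t^+=G'_rM_t^0$, and the restriction of $\hat\phi$ to $M_t^+$ is $P_t$-invariant and trivial on $M_t^0$. At one extreme, $M_s=J$ and $P_s=\K'J$. At the other, for small $t$, we have $M_t^+=G_r$, and $P_t$ equals $K_\sigma:=\K'G_{0+}$.

Let $A$ be the maximal central torus of $G'$. Write $\fg=\fg'\oplus\fn$, where $\fn$ is the sum of the non-zero weight spaces $\fn_\lambda$ of $A$, and extend $X$ by zero on $\fn$. Let $\ell_t:G_t\to\fn_{t:t+}$ be the $\fn$-component of the leading term. It is a surjective homomorphism with kernel $G'_tG_{t+}$, and $\ell_s$ identifies $V$ with $\fn_{s:s+}$. By genericity,
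\begin{equation}\label{dual}
\text{the annihilator of $\fn_t$ for the pairing $\Lambda(X[Y,Z])$ on $\fn$ is $\fn_{(r-t)+}$.}
\end{equation}
Since $X$ kills $[\fg',\fg]$, we also have
\begin{equation}\label{comm}
\hat\phi(a\inv b\inv ab)=\Lambda\bigl(X[\ell_{r-t}(a),\ell_t(b)]\bigr)\qquad(a\in M_t,\ b\in G_t).
\end{equation}

Let $E/F$ be a finite tame Galois extension splitting a maximal torus of $G'$ whose apartment contains $x$. Put $L=EF^{\mathrm{un}}$ and $\Gamma=\Gal(L/F)$. Over $E$, choose opposite parabolic subgroups with Levi component $G'$ and unipotent radicals $U^\pm$, so that $\fn=\fu^+\oplus\fu^-$. Over $E$ or $L$, each element of $G_t$ has a unique \emph{Iwahori decomposition} $u^-mu^+$ with $u^\pm\in U^\pm_t$ and $m\in G'_t$. The groups $(G',G)_{(a,b)}$ decompose similarly. Hence the decomposition remains unique modulo any such group that is normal in $G_t$.

\section{Conjugacy modulo filtration subgroups}

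Fix $t>0$, and let $H$ be one of $M_t$, $M_t^0$ (with $t\le s$), $G_r$, or $G_{r+}$. Put $\bP=G(L)_t/H(L)$, and let $\bP'$ be the image in it of $G'(L)_t$. Applying Greenberg's functor to the smooth models of \cite{Yu2} makes $\bP$ the group of $\bar\ff$-points of a connected unipotent group, taken up to perfection (see \cite[\S2]{BC}).

The images in $\bP$ of filtration subgroups are closed. Each element of $\K'$ acts algebraically, and $A(L)_0$ acts through a connected algebraic group. The inertia subgroup of $\Gamma$ is finite of order prime to $p$ and acts algebraically. A lift of Frobenius acts as a Frobenius endomorphism.

\begin{lemma}\label{coprime}
Let $Y$ be a coset of a closed connected subgroup $\bC$ of $\bP$.
\begin{enumerate}
\item If $Y$ is $A(L)_0$-stable, then $Y\cap\bP'$ is non-empty and connected.
\item If $Y$ is $\Gamma$-stable, then it meets the image of $G_t$. If also $Y\subseteq\bP'$, then it meets the image of $G'_t$.
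\end{enumerate}
\end{lemma}

\begin{proof}
Let a finite group $B$ of order prime to $p$ act on a connected unipotent group $\bC$, and compatibly on a $\bC$-torsor $Y$. We claim that $Y^B$ is non-empty and $\bC^B$ is connected. If $\bC$ is commutative, then it is uniquely $|B|$-divisible. Averaging over $B$ gives a fixed point in $Y$ and a retraction of $\bC$ onto $\bC^B$. In general, apply induction to $Y/[\bC,\bC]$, and to the fibers of $Y$ over its fixed points. This produces a fixed point, and shows that $\bC^B$ is an extension of a connected group by a connected group.

For (1), take $B=A[m]$, where $m$ is prime to $p$ and so large that no weight of $\fn$ is trivial on $B$. The Iwahori decomposition gives $\bP^B=\bP'$.

For (2), take $B$ to be the inertia group, and apply Lang's theorem to the $\bC^B$-torsor $Y^B$. This gives a $\Gamma$-fixed point of $Y$. By \cite[Proposition 2.2]{Yu1}, the groups $\bP^\Gamma$ and $(\bP')^\Gamma$ are the images of $G_t$ and $G'_t$.
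\end{proof}

\begin{prop}\label{fusion}
Suppose that $\gamma_1,\gamma_2\in\K'$, $g\in G_t$, and $\gamma_1^g\in\gamma_2H$. Then there is $h\in G'_t$ with $\gamma_1^h\in\gamma_2(H\cap G')$.
\end{prop}

\begin{proof}
The set $\{y\in\bP:\gamma_1^y\in\gamma_2H(L)\}$ is a coset of the centralizer of $\gamma_1$ in $\bP$. It is stable under $\Gamma$, and under $A(L)_0$ because $A$ centralizes $\gamma_1$ and $\gamma_2$. Let $Y$ be its connected component through $g$. Then $Y$ is $\Gamma$-stable because $g$ is rational. It is $A(L)_0$-stable because that group acts through a connected group. By Lemma \ref{coprime}(1), $Y\cap\bP'$ is a coset of a connected subgroup. It is $\Gamma$-stable, so Lemma \ref{coprime}(2) supplies $h$.
\end{proof}

For $\gamma\in G'(E)$ fixing $\bar x$, put
\[
\Delta(\gamma)=\tfrac12\ord\det(1-\gamma\mid\fn)\in[0,\infty].
\]
Since $\fn_\lambda$ and $\fn_{-\lambda}$ are dual, this equals $\ord\det(1-\gamma\mid\fu^\pm)$ for either sign. The next lemma is used only in \S5.3 and \S7.

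\begin{lemma}\label{solve}
Work over $E$ or $L$. Let $R$ be a subgroup of $U^+$ or $U^-$, generated by root groups and normalized by $G'$. Suppose that $\Delta_R=\ord\det(1-\gamma\mid\Lie R)$ is finite. Then $\gamma$ commutes with no non-trivial element of $R$. If $m>\Delta_R$ and $k\in R_m$, then $(\gamma k)^u=\gamma$ for some $u\in R_{m-\Delta_R}$.
\end{lemma}

\begin{proof}
Filter $R$ by the weights of a cocharacter of $A$ that is positive on $\Lie R$. The graded pieces are isomorphic to the corresponding weight spaces of $\Lie R$, compatibly with depth and with the action of $G'$. The operator $1-\gamma\inv$ is invertible on each of them, which proves the first assertion.

Let $\Delta_j$ be the valuation of its determinant on the $j$th piece. By Cramer's rule, its inverse there lowers depth by at most $\Delta_j$. Thus a conjugation by an element of depth at least $m-\Delta_1$ kills the first component of $k$, and leaves an element of depth at least $m-\Delta_1$. Continue through the filtration, and use $\sum\Delta_j=\Delta_R$.
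\end{proof}

\section{Vanishing results}

Fix a discrete, torsion-free, cocompact subgroup $Z_0$ of $Z(G)$. Each character of $Z_0$ extends to an unramified character of $G$. Twisting $\phi$ by such a character does not change $\hat\phi$ on compact subgroups, so in this section and in \S5.2 we may assume that $\phi$ is trivial on $Z_0$.

Let $\CF_t$ be the space of class functions $f$ on $P_t/Z_0$ such that $f(gk)=f(g)\hat\phi(k)$ for $k\in M_t^+$. These are functions on a finite quotient, and $\CF_t$ has an orthonormal basis of irreducible characters. Define $\CF'$ in the same way, using $\K'$ and $G'_r$. For $t<s$, the space $\CF_{t+}$ consists of functions on $P_{t+}=\K'G_{t+}$ that transform by $\hat\phi$ under $M_t$. For all but finitely many $t$, it coincides with $\CF_t$.

\begin{lemma}\label{clifford}
For $0<t<s$, induction is an isometry of $\CF_{t+}$ onto $\CF_t$.
\end{lemma}

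\begin{proof}
The group $M_t/G_{r+}$ is Abelian. The extensions to $M_t$ of $\hat\phi|_{M_t^+}$ form a torsor under the dual of $\fn_{r-t:(r-t)+}$. By \eqref{dual} and \eqref{comm}, $P_t$ permutes them transitively, and the stabilizer of $\hat\phi$ is $P_{t+}$. By Clifford theory, induction is therefore a bijection between the two bases of irreducible characters.
\end{proof}

\begin{prop}\label{vanish}
For $0<t\le s$, restriction is a bijection $\CF_t\to\CF'$. Every element of $\CF_t$ vanishes off the conjugates of $\K'M_t^+$.
\end{prop}

\begin{proof}
Given $f'\in\CF'$, put $f((\gamma k)^g)=f'(\gamma)$ for $\gamma\in\K'$, $k\in M_t^0$, and $g\in P_t$, and put $f=0$ elsewhere. By Proposition \ref{fusion} with $H=M_t^0$, this is well defined. It lies in $\CF_t$ and extends $f'$. Thus restriction is surjective, and both assertions will follow once we know that $\dim\CF_t\le\dim\CF'$. By Lemma \ref{clifford}, it suffices to prove the vanishing assertion for $t=s$.

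Let $f\in\CF_s$, $\gamma\in\K'$, and $j\in J$. If $\ell_s(j)\in(1-\gamma\inv)V$, then $\gamma j$ is $J$-conjugate into $\gamma M_s^+$. Otherwise, there is $v\in J$ with $\ell_s(v)\in V^\gamma$ and $\hat\phi(j\inv v\inv jv)\ne1$. Write $\gamma^v=\gamma kk^0$, with $k\in G'_r$ and $k^0\in M_s^0$. By Proposition \ref{fusion}, $\gamma$ and $\gamma k$ are conjugate in $\K'/G'_{r+}$, so $\phi(k)=1$. Hence
\[
f(\gamma j)=f((\gamma j)^v)=f(\gamma j)\,\hat\phi(j\inv v\inv jv),
\]
and $f(\gamma j)=0$.
\end{proof}

\section{Induction to $\stab_{G'}(\bar x)G_{x,0+}$}

In this section, $\gamma$ is an arbitrary element of $\K'$. It need not be tame, or even semisimple.

\subsection{Gauss sums}
Put $\nu(g)=\gamma\inv\gamma^g$, so that
\begin{equation}\label{cocycle}
\nu(g_1g_2)=\nu(g_2)\,\nu(g_1)^{g_2}.
\end{equation}
For $0<t<s$, let $C_t=\{g\in G_t:\nu(g)\in M_t\}$ be the centralizer of $\gamma$ modulo $M_t$. For $g\in C_t$, put
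\[
\bar g=\ell_t(g),\qquad g^\sharp=\ell_{r-t}(\nu(g)).
\]
Both are homomorphisms. Let $\fa_t=\{\bar g:g\in C_t\}$, a finite $\mathbb F_p$-vector space. We use the same notation on $C_t(L)$. Subscripts $\pm$ denote components in $\fu^\pm$.

\begin{lemma}\label{quad}
The rule $Q_t(\bar g)=X[g^\sharp_-,\bar g_+]$ defines an $\mathbb F_p$-quadratic map $Q_t:\fa_t\to\ff$, whose polarization at $(\bar g_1,\bar g_2)$ is $X[g_1^\sharp,\bar g_2]$. For $g\in C_t$, we have $\hat\phi(\nu(g))=\Lambda(Q_t(\bar g))$. If $p$ is odd, then $Q_t(\bar g)=\frac12X[g^\sharp,\bar g]$.
\end{lemma}

\begin{proof}
Suppose first that the derived group of $G$, hence also that of $G'$, is simply connected. Then $\Lie(G'_{\mathrm{der}})$ is spanned by root vectors and coroot vectors, so the invariant functional $X$ kills it.

Let $\chi:M_t(L)\to\bar\ff$ be the homomorphism that is given by $X$ on $G'(L)_r$ and is trivial on $(G',G)(L)_{(r+,r-t)}$. On $M_t$, it takes values in $\ff$, and $\hat\phi=\Lambda\circ\chi$. Put $q=\chi\circ\nu$ on $C_t(L)$. By \eqref{cocycle},
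\begin{equation}\label{polar}
q(g_1g_2)=q(g_1)+q(g_2)+X[g_1^\sharp,\bar g_2].
\end{equation}
Let $g=u^-mu^+$ be the Iwahori decomposition of $g\in C_t(L)$. By its uniqueness modulo $M_t(L)$, each factor lies in $C_t(L)$. We have $q(u^\pm)=0$ because $\nu(u^\pm)\in U^\pm$, and $q(m)=0$ because $\nu(m)\in G'_{\mathrm{der}}$. Also $\bar m=m^\sharp=0$. Thus \eqref{polar} gives $q(g)=X[g^\sharp_-,\bar g_+]$.

In particular, $q(c)=0$ whenever $\bar c=0$, and then $q(gc)=q(g)$ by \eqref{polar}. So $q$ descends to a map $Q_t$ on $\fa_t$, with the stated polarization and with $Q_t(n\bar g)=n^2Q_t(\bar g)$. Taking $g_1=g_2=g$ in \eqref{polar} gives $2Q_t(\bar g)=X[g^\sharp,\bar g]$.

In general, pull back $G'$, $\phi$, and $X$ to a tame $z$-extension $\widetilde G\to G$, and lift $\gamma$. The filtration subgroups of $\widetilde G$ surject onto those of $G$ \cite[\S3.5]{Ka}, and $\fn$ is unchanged. A lift $\tilde g\in\widetilde G_t$ of $g\in C_t$ conjugates $\tilde\gamma$ into $\widetilde\K'\widetilde G_{r-t}=\widetilde\K'\widetilde M_t$. By Proposition \ref{fusion}, $\tilde g\tilde h\in\widetilde C_t$ for some $\tilde h\in\widetilde G'_t$. The image $h$ of $\tilde h$ then lies in $C_t\cap G'$. Since $\phi$ kills commutators in $G'$, replacing $g$ by $gh$ changes none of $\bar g$, $g^\sharp$, and $\hat\phi(\nu(g))$. So the result for $G$ follows from that for $\widetilde G$.
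\end{proof}

\begin{defn}
Put
\[
\tG(\gamma)=\prod_{0<t<s}\ \sum_{Z\in\fa_t}\Lambda(Q_t(Z)),\qquad \GG(\gamma)=\tG(\gamma)/|\tG(\gamma)|.
\]
Let $N(\gamma)$ be the number of fixed points of $\gamma$ on
\[
K_\sigma/\K'G_r=G_{0+}/G'_{0+}G_r.
\]
\end{defn}

Almost all factors of $\tG(\gamma)$ equal $1$, and we shall see that none vanishes. Each is the Gauss sum of a quadratic form over $\mathbb F_p$. Hence $\GG(\gamma)$ is a fourth root of unity, determined by the ranks and discriminants of these forms (by their Arf invariants, if $p=2$). All three functions depend only on the class of $\gamma$ in $\K'/G'_r$.

\subsection{A formula for $\theta_\sigma$}
The following extends \cite[Propositions 4.3 and 5.3.3]{AS} to all elements.

\begin{prop}\label{onestep}
Let $\tilde\rho$ be a finite-dimensional smooth representation of $\K'J$ on which $M_s^+$ acts by $\hat\phi$, and put $\sigma=\Ind_{\K'J}^{K_\sigma}\tilde\rho$. Then $\theta_\sigma$ vanishes off the conjugates of $\K'G_r$. For $\gamma\in\K'$ and $k\in G_r$,
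\[
\theta_\sigma(\gamma k)=\tG(\gamma)\,\theta_{\tilde\rho}(\gamma)\,\hat\phi(k),
\qquad\text{and}\qquad |\tG(\gamma)|^2=N(\gamma)/|V^\gamma|.
\]
\end{prop}

\begin{proof}
We may assume that $\tilde\rho$ is irreducible and, after an unramified twist, trivial on $Z_0$. Then $\theta_\sigma\in\CF_t$ for small $t$. This gives the dependence on $k$, and Proposition \ref{vanish} gives the vanishing.

Let $t<s$ and $f\in\CF_{t+}$. The value at $\gamma$ of the induced function is $\sum\dot f(\gamma^g)$, summed over $g\in G_t/G'_tG_{t+}\cong\fn_{t:t+}$. If a term is non-zero, then, by Proposition \ref{vanish}, we may choose $g$ in its coset so that $\gamma^g\in\K'M_t$. By Proposition \ref{fusion}, we may then multiply $g$ by an element of $G'_t$ to arrange that $g\in C_t$. Conversely, for $g\in C_t$, the term is $f(\gamma)\hat\phi(\nu(g))$. By Lemma \ref{quad},
\[
(\Ind f)(\gamma)=f(\gamma)\sum_{Z\in\fa_t}\Lambda(Q_t(Z)).
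\]
Inducing in stages gives $(\Ind_{P_s}^{K_\sigma}f)(\gamma)=\tG(\gamma)f(\gamma)$ for all $f\in\CF_s$ and all $\gamma\in\K'$.

It remains to compute the absolute value. Let $z'$, $z_s$, and $z$ be the orders of the centralizers of $\gamma$ in $\K'/Z_0G'_r$, $P_s/Z_0M_s^+$, and $K_\sigma/Z_0G_r$. Let $f\in\CF_s$ extend the function on $\K'$ that equals $\phi$ on the conjugates of $\gamma Z_0G'_r$ and is zero elsewhere. By Proposition \ref{vanish} and the formula just proved, each of $f$ and $\Ind f$ is supported on a single class of the relevant quotient. Their squared norms are $1/z_s$ and $|\tG(\gamma)|^2/z$. By Lemma \ref{clifford}, $|\tG(\gamma)|^2=z/z_s$.

By Proposition \ref{fusion}, the class of $\gamma$ in each of the two larger quotients meets $\K'/Z_0G'_r$ in a single class. Therefore $z/z'$ and $z_s/z'$ are the numbers of fixed points of $\gamma$ on $K_\sigma/\K'G_r$ and on $P_s/\K'M_s^+=V$.
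\end{proof}

In Yu's case, take $\tilde\rho=\Ind_K^{\K'J}(\rho\otimes\phi_d\inv)$. By \eqref{yu}, its restriction to $\K'$ is $\tau_{d-1}\otimes\tilde\phi$. So
\begin{equation}\label{psi}
\theta_\sigma(\gamma)=\psi(\gamma)\,\theta_{\tau_{d-1}}(\gamma),\qquad\text{where}\quad\psi(\gamma):=\theta_{\tilde\phi}(\gamma\ltimes1)\,\tG(\gamma).
\end{equation}

\subsection{Passage to the Lie algebra}
In this subsection, $p$ is odd. The image of $\gamma$ in the adjoint group is a commuting product of an element $\gamma_0$ of finite order prime to $p$ and a topologically unipotent element. Write $\fn=\fn^0\oplus\fn^1$, where $\fn^0$ is the kernel and $\fn^1$ the image of $1-\gamma_0$. Decompose $V=V^0\oplus V^1$ similarly. Put
\[
q_\gamma(Z)=\tfrac12X[\gamma Z,Z]=\tfrac12X[(1-\gamma\inv)Z,Z].
\]
Let $\varepsilon_x(\gamma)=\pm1$ be the value at $\gamma_0$ of the Weil character of $\mathrm{Sp}(V^1)$. This is the sign $\varepsilon(\phi,\gamma)$ of \cite[\S3]{AS}. The next lemma is a form of a known formula \cite{Ho,Ge}. We prove it in order to fix the signs.

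\begin{lemma}\label{weil}
We have $\theta_{\tilde\phi}(\gamma\ltimes1)=\varepsilon_x(\gamma)|V^0|^{-1/2}\sum_{v\in V^0}\Lambda(q_\gamma(v))$. In particular, $\psi(\gamma)$ is $N(\gamma)^{1/2}$ times a fourth root of unity.
\end{lemma}

\begin{proof}
Weil characters are multiplicative in orthogonal sums, and equal $\pm1$ at elements without non-zero fixed vectors \cite[Corollary 2.5 and Theorem 4.9.1]{Ge}. The values of a character at an element and at its prime-to-$p$ part are congruent modulo a prime above $p$. Hence $V^1$ contributes $\varepsilon_x(\gamma)$. Likewise, if $W$ is the Weil representation for $V^0$, then $\tr W(-\gamma)=\tr W(-1)=:c\in\{\pm1\}$.

The Heisenberg operators $h(v)$, for $v\in V^0$, satisfy
\[
h(v)h(w)=\Lambda(\tfrac12X[v,w])h(v+w).
\]
Their sum intertwines $h(w)$ with $h(-w)$ and has trace $|V^0|^{1/2}$. It therefore equals $c|V^0|^{1/2}W(-1)$. Moreover,
\[
W(-\gamma)h((1+\gamma\inv)v)=\Lambda(q_\gamma(v))\,h(-v)W(-\gamma)h(v).
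\]
Take traces and sum over $v$. Since $1+\gamma\inv$ is invertible on $V^0$, we obtain $|V^0|^{1/2}\tr W(\gamma)=\sum_v\Lambda(q_\gamma(v))$.

The radical of $q_\gamma$ on $V^0$ is $V^\gamma$, so $|\tr W(\gamma)|^2=|V^\gamma|$. The last assertion now follows from Proposition \ref{onestep}.
\end{proof}

\begin{lemma}\label{lift}
Suppose that $p$ is good for $G$, or that $\Delta(\gamma)<r$. For $0<t<s$, put $\mathfrak c_t=\{Z\in\fn_t:(1-\gamma\inv)Z\in\fn_{r-t}\}$. Then $\fa_t$ is the image of $\mathfrak c_t$ in $\fn_{t:t+}$, and $Q_t$ is induced by $q_\gamma$.
\end{lemma}

\begin{proof}
We first show that, for $Z\in\mathfrak c_t$, there is $g\in C_t$ such that
\begin{equation}\label{match}
(\bar g,g^\sharp)\text{ is the image of }(Z,(1-\gamma\inv)Z).
\end{equation}

It is enough to find $g$ in $C_t(L)$. Indeed, let $\bC$ be the image of $C_t(L)$ in $\bP=G(L)_t/G(L)_{r+}$, and put $\kappa(g)=(\bar g,g^\sharp)$. This homomorphism is $A(L)_0$-equivariant and kills $\bC\cap\bP'$. By Lemma \ref{coprime}(1), every component of $\bC$ meets $\bP'$, so $\kappa(\bC)=\kappa(\bC^\circ)$. Similarly, every component of $\bC^\circ\cap\ker\kappa$ meets its connected subgroup $\bC^\circ\cap\bP'$, so $\bC^\circ\cap\ker\kappa$ is connected. Now apply Lemma \ref{coprime}(2) to a fiber of $\kappa|_{\bC^\circ}$ over a rational point.

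Over $L$, we may assume that $Z$ is a non-zero vector in one weight space $\fn_\lambda$, of depth exactly $t'\ge t$. Let $U_{(\lambda)}$ be generated by the root groups of weights $j\lambda$ with $j\ge1$, and $R$ by those with $j\ge p$. In characteristic zero, the root coordinates of weight $j\lambda$ of $\exp Z$ are homogeneous polynomials of degree $j$ in the Chevalley coordinates of $Z$. For $j<p$, the Campbell--Hausdorff formula shows that their coefficients lie in $\mathbb Z_{(p)}$. Using these polynomials for $j<p$, and $0$ for $j\ge p$, we obtain a map $e:\fn_\lambda\to U_{(\lambda)}$. It is $G'$-equivariant modulo $R$, since this is true over $\mathbb Q$.

The coordinates of weight $j\lambda$ of $e(Z)$ have depth at least $jt'$. The elements of $U_{(\lambda)}$ with this property form its intersection with a parahoric subgroup, at a translate of $x$ by $X_*(A)\otimes\mathbb R$. That group is normalized by $\gamma$. Hence
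\[
\nu(e(Z))=k\nu_0,\qquad\text{with $k\in R_{pt'}$ and $\nu_0=e(\gamma\inv Z)\inv e(Z)$.}
\]
The coordinates of $e(Z)$ and $e(\gamma\inv Z)$ with $j\ge2$ differ by terms of depth greater than $r-t$. So $\nu_0$ has depth at least $r-t$, and leading term $(1-\gamma\inv)Z$.

If $p$ is good, then it exceeds every coefficient of every highest root. So $R$ is trivial, and $g=e(Z)$ satisfies \eqref{match}. Suppose instead that $\Delta(\gamma)<r$. By Cramer's rule, $\ord\det(1-\gamma\mid\fn_\lambda)\ge r-t-t'$. Hence $\Delta_R<t+t'$, and $pt'-\Delta_R>t$. Lemma \ref{solve} gives $u\in R_{t+}$ with $(\gamma k)^u=\gamma$. Then $g=e(Z)u$ has $\nu(g)=\nu_0^u$, and satisfies \eqref{match}.

Thus $\fa_t$ contains the image of $\mathfrak c_t$, and, by Lemma \ref{quad}, $Q_t$ is induced there by $q_\gamma$. Conversely, let $g\in C_t$. For $Z\in\mathfrak c_t\cap\fn_{t+}$, we have found $c\in C_t$ with $\bar c=0$ and $c^\sharp$ the image of $(1-\gamma\inv)Z$. The polarization $X[c^\sharp,\bar g]$ vanishes, since $\bar c=0$. So a lift of $\bar g$ to $\fn_t$ annihilates $\fn_{r-t}\cap(1-\gamma\inv)\fn_{t+}$. By \eqref{dual}, it lies in $\fn_{t+}+\{Y:(1-\gamma)Y\in\fn_{r-t}\}$. Hence $\bar g$ is in the image of $\mathfrak c_t$.
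\end{proof}

\begin{prop}\label{linear}
Suppose that $p$ is good for $G$, or that $\Delta(\gamma)<r$. Then
\[
\psi(\gamma)=\varepsilon_x(\gamma)\int_{\fn^0_{0+}}\Lambda(q_\gamma(Z))\,dZ,
\]
where $dZ$ is self-dual for the pairing \eqref{dual} on $\fn^0$. If $\Delta(\gamma)<r$, then the integral equals $|\det(1-\gamma\mid\fn)|^{-1/2}\,\omega(\gamma)$, where $\omega(\gamma)$ is the Weil index of $\Lambda\circ q_\gamma$ on $\fn^0$.
\end{prop}

\begin{proof}
Write $I(t)$ for the integral over $\fn^0_t$. Since $\vol(\fn^0_{s+})=|V^0|^{-1/2}$, Lemma \ref{weil} says that $\theta_{\tilde\phi}(\gamma\ltimes1)=\varepsilon_x(\gamma)I(s)$.

The polarization of $q_\gamma$ is $b(Y,Z)=\frac12X[(\gamma-\gamma\inv)Y,Z]$. The operator $1+\gamma$ is an automorphism of every $\fn^0_t$. So, for $Y\in\fn^0$, the character $\Lambda\circ b(Y,\cdot)$ is trivial on $\fn^0_{t+}$ exactly when $(1-\gamma\inv)Y\in\fn_{r-t}$.

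The integral over a coset $Y+\fn^0_{t+}$ vanishes unless this character is trivial on the radical of $\Lambda\circ b$ in $\fn^0_{t+}$. If it is, then we can change $Y$ within its coset so that the character is trivial on all of $\fn^0_{t+}$. The integral is then $\Lambda(q_\gamma(Y))I(t+)$. Since $1-\gamma\inv$ is an automorphism of every $\fn^1_t$, the space $\fn^1$ contributes nothing to the image of $\mathfrak c_t$. By Lemma \ref{lift},
\[
I(t)=I(t+)\sum_{Z\in\fa_t}\Lambda(Q_t(Z))\qquad(0<t<s).
\]
This proves the first formula.

If $\Delta(\gamma)<r$, then the $b$-dual $(1-\gamma\inv)\inv\fn^0_r$ of $\fn^0_{0+}$ is contained in $\fn^0_{0+}$. Hence $I(0+)/|I(0+)|$ is the Weil index, and $|I(0+)|^2$ is the product of the volumes of these two lattices. That product is $|\det(1-\gamma\mid\fn)|\inv$.
\end{proof}

\section{The full character formula}

Now $p$ is arbitrary again. For $0\le i<d$, write $\GG_i$, $N_i$, and $\psi_i$ for the functions of \S5 attached to $(G^i,G^{i+1},\phi_i)$. Put
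\[
D=\K^0G^1_{r_0}\cdots G^d_{r_{d-1}}\subseteq \K^0K_+.
\]
For $\delta\in D$ and $i<d$, choose $\delta_i\in\K^i$ with $\delta\in\delta_iG_{r_i}$. It is unique modulo $G^i_{r_i}$.

\begin{thm}\label{main}
Let $\rho$ be a representation of type $\Phi$. For $\delta\in D$, put
\[
\Psi(\delta)=\theta_\rho(\delta)\prod_{i=0}^{d-1}\frac{\GG_i(\delta_i)}{\bigl(N_i(\delta_i)\,|V_i^{\delta_i}|\bigr)^{1/2}}.
\]
\begin{enumerate}
\item For every $\gamma\in\stab_G(\bar x)$,
\[
\theta_\tau(\gamma)=\sum_{g\in\K/D,\ \gamma^g\in D}\Psi(\gamma^g).
\]
\item If $\pi$ is irreducible, then, for every regular semisimple $\gamma\in G$,
\[
\Theta_\pi(\gamma)=\sideset{}{'}\sum_{g\in G/D,\ \gamma^g\in D}\Psi(\gamma^g).
\]
\item In Yu's case, with $d>0$,
\[
\Psi(\delta)=\theta_{\rho_0}(\delta_0)\prod_{i=0}^d\hat\phi_i(\delta)\prod_{i=0}^{d-1}\overline{\psi_i(\delta_i)}^{\,-1}.
\]
If $p$ is good, then $\psi_i$ is given at every element by Proposition \ref{linear}.
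\end{enumerate}
\end{thm}

Note that $\theta_\rho(\delta)=\theta_\rho(\delta_0)\Phi(\delta_0\inv\delta)$. Thus, for any $p$, the representation $\rho$ enters only through its character on $\K^0$.

\begin{proof}
Statement (1) says that $\theta_\tau=\Ind_D^{\K}\Psi$. We argue by induction on $d$, the case $d=0$ being trivial. Twisting $\rho$ by a character of $G$ multiplies both sides by that character, so we may assume that $\phi_d=1$. For $i<d-1$, the character $\hat\phi_i$ is trivial on $J$. Hence Proposition \ref{onestep} applies to $\tilde\rho=\Ind_K^{\K'J}\rho$, and $\tau=\Ind_{K_\sigma}^{\K}\sigma$.

Extend $N$ to $K_\sigma$ as the permutation character on $K_\sigma/\K'G_r$. Restricting a class function on $K_\sigma$ to $\K'G_r$, and then inducing it back, multiplies it by $N$. By Proposition \ref{onestep}, $\theta_\sigma$ vanishes wherever $N$ does. Therefore
\begin{equation}\label{lef}
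\theta_\sigma=\Ind_{\K'G_r}^{K_\sigma}\bigl(\theta_\sigma/N\bigr)=\Ind_{\K'G_r}^{K_\sigma}\bigl(\theta_{\tilde\rho}\cdot\tG/N\bigr).
\end{equation}
By the same proposition, $\tG/N$ is the factor of $\Psi$ indexed by $d-1$. Let $\Psi'$ be $\Psi$ with that factor omitted.

Since $\K'J=\K'K$ and $\K'\cap K=K^{d-1}$, Mackey's formula gives
\[
\tilde\rho|_{\K'}=\Ind_{K^{d-1}}^{\K'}(\rho|_{K^{d-1}}).
\]
The representation $\rho|_{K^{d-1}}$ is of the type attached to $(G^0,\dots,G^{d-1})$ and $(\phi_0,\dots,\phi_{d-1})$. Let $D'$ be the analogue of $D$ for this sequence. By induction, $\theta_{\tilde\rho}=\Ind_{D'}^{\K'}\Psi'$ on $\K'$.

We have $D=D'G_r$ and $\K'G_r/D=\K'/D'$. Both $\theta_{\tilde\rho}$ and $\Psi'$ transform under $G_r$ by the invariant character $\hat\phi$. Hence $\theta_{\tilde\rho}=\Ind_D^{\K'G_r}\Psi'$ on $\K'G_r$. Substituting in \eqref{lef} and inducing to $\K$ gives (1).

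Statement (2) follows from (1) and Lemma \ref{hc}. For (3), equation \eqref{yu} gives
\[
\theta_\rho(\delta)=\theta_{\rho_0}(\delta_0)\,\Phi(\delta)\prod_{i=0}^{d-1}\theta_{\tilde\phi_i}(\delta_0\ltimes1).
\]
The elements $\delta_0$ and $\delta_i$ act in the same way on $V_i$. So the $i$th Weil character and the $i$th factor of $\Psi$ combine to give $\psi_i(\delta_i)/N_i(\delta_i)$. By Lemma \ref{weil}, this is $\overline{\psi_i(\delta_i)}^{\,-1}$.
\end{proof}

\section{Reduction to depth zero}

In this section we are in Yu's case. To collect the terms of our sum into a character of $G'$, we need a sign that does not depend on $x$.

For $y$ in the building of $G'$, let $\epsilon_y$ be the quadratic character of $\stab_{G'}(\bar y)/G'_{y,0+}$ constructed in \cite[Theorem 3.4]{FKS}. It is pulled back from the adjoint group, and is compatible with conjugation by $G'$. We need the following consequence of its explicit description there. Let $T$ be a tame maximal torus, in the image of $G'$ in the adjoint group, whose building contains $y$. On the bounded part of $T$,
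\begin{equation}\label{fks}
\epsilon_y=\eta\cdot\prod_\alpha\operatorname{sgn}_{\ff_\alpha}\circ\,\alpha,
\end{equation}
where $\eta$ does not change as $y$ moves in the building of $T$. The product runs over the $\Gal(F^{\mathrm{sep}}/F)\times\{\pm1\}$-orbits of asymmetric roots that occur in $\fn_{y,s:s+}$, and $\operatorname{sgn}_{\ff_\alpha}$ is the quadratic character of the residue field of the field of definition of $\alpha$. The contributions of symmetric roots go into $\eta$, because such roots are constant on the building of $T$.

\begin{lemma}\label{sign}
Let $\gamma\in G'$ be bounded modulo $Z(G)$, with $\det(1-\gamma\mid\fn)\neq0$. Choose $y$ in the building of $G'$ with $\gamma\bar y=\bar y$. Then the fourth root of unity $w(\gamma)=\epsilon_y(\gamma)\varepsilon_y(\gamma)\omega(\gamma)$ is independent of $y$. Hence $w$ is invariant under conjugation by $G'$.
\end{lemma}

\begin{proof}
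The Weil index does not involve $y$, and the two signs depend only on $\gamma_0$. Any two points fixed by $\gamma_0$ lie in the building of a tame maximal torus containing $\gamma_0$ (see the proof of \cite[Lemma 3.5]{FKS}). Decompose $V^1$ according to orbits of roots of this torus. The summands for symmetric orbits are the same at the two points. An asymmetric orbit that occurs contributes $\operatorname{sgn}_{\ff_\alpha}(\alpha(\gamma_0))$ to $\varepsilon_y(\gamma)$, as in the proof of \cite[Proposition 3.8]{AS}. This cancels the corresponding factor of \eqref{fks}.
\end{proof}

\begin{lemma}\label{hensel}
Let $\gamma\in\K'G_r$ be regular semisimple, with $\ord D_G(\gamma)<2r$. Then the elements $h\in G_{0+}$ with $\gamma^h\in G'$ form exactly one coset of $G'_{0+}$.
\end{lemma}

\begin{proof}
Choose $\gamma'\in\K'$ with $\gamma\in\gamma'G_r$. We first show that $\Delta(\gamma')<r$. Over a valued extension with value group $\mathbb R$, choose a basis of $\fg_0$ adapted to $\fg'\oplus\fu^+\oplus\fu^-$. Let $d_1\le d_2\le\cdots$ be the valuations of the elementary divisors of $1-\Ad\gamma'$. The matrix $1-\Ad\gamma$ is congruent to this one modulo elements of valuation at least $r$. So its $j\times j$ minors have valuation at least $\sum_{i\le j}\min(d_i,r)$.

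At least $\operatorname{rk}G$ of the $d_i$ coming from $\fg'$ are infinite. Those coming from each of $\fu^\pm$ add up to $\Delta(\gamma')$. Taking $j=\dim G-\operatorname{rk}G$, we find that $\ord D_G(\gamma)\ge2\min(\Delta(\gamma'),r)$. Thus $\Delta:=\Delta(\gamma')<r$.

Work over $E$, and suppose that $\gamma\in\gamma'G(E)_m$ with $m\ge r$. Changing $\gamma'$ by an element of $G'(E)_m$ does not change $\Delta$. So we may write $\gamma=\gamma'k^-k^+$, with $k^\pm\in U^\pm_m$. Lemma \ref{solve} gives $u^\pm\in U^\pm_{m-\Delta}$ with $(\gamma'k^\pm)^{u^\pm}=\gamma'$. Then $\gamma^{u^-u^+}\in\gamma'G(E)_{2m-\Delta}$. Since $2m-\Delta\ge m+(r-\Delta)$, iterating this step converges to an element $h\in G(E)_{0+}$ with $\gamma^h\in G'(E)$.

Suppose that $\gamma^{hy}$ also lies in $G'(E)$, where $y=u^-mu^+\in G(E)_{0+}$. Compare the Iwahori decompositions of the two sides of $\gamma^hy=y\gamma^{hy}$. We find that $u^-$ commutes with $\gamma^h$, and $u^+$ with $\gamma^{hy}$. Both elements are regular semisimple in $G$, so $u^\pm=1$ by Lemma \ref{solve}. Thus the coset $hG'(E)_{0+}$ is unique, hence Galois-stable. It contains a rational point, because $H^1(\Gal(E/F),G'(E)_{0+})$ is trivial.
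\end{proof}

Let $\pi'$ be the compact induction of $\tau_{d-1}\otimes\epsilon_x$ to $G'$. It is Yu's representation for the truncated datum, with $\rho_0$ twisted by $\epsilon_x$, so it is irreducible and supercuspidal.

\begin{thm}\label{closed}
Let $\gamma\in G$ be regular semisimple and bounded modulo $Z(G)$. If $\ord D_G(\gamma)<2r$, then
\[
|D_G(\gamma)|^{1/2}\Theta_\pi(\gamma)=\phi_d(\gamma)\sum_{g\in G/G',\ \gamma^g\in G'}w(\gamma^g)\,|D_{G'}(\gamma^g)|^{1/2}\,\Theta_{\pi'}(\gamma^g).
\]
\end{thm}

\begin{proof}
The sum is finite. Indeed, a coset $gG'$ in it is determined by the embedding $a\mapsto gag\inv$ of $A$ in the maximal torus containing $\gamma$, and any two such embeddings differ by an element of the absolute Weyl group.

By Lemma \ref{hc}, $\Theta_\pi(\gamma)=\phi_d(\gamma)\sum'_{g\in G/K_\sigma}\dot\theta_\sigma(\gamma^g)$. By Proposition \ref{onestep} and Lemma \ref{hensel}, the set $\{g\in G/\K':\gamma^g\in\K'\}$ maps injectively to $G/K_\sigma$, and its image contains every coset that contributes. For $g$ in this set, $\Delta(\gamma^g)\le\frac12\ord D_G(\gamma)<r$. By \eqref{psi} and Proposition \ref{linear},
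\[
\theta_\sigma(\gamma^g)=|\det(1-\gamma^g\mid\fn)|^{-1/2}\,w(\gamma^g)\,\theta_{\tau_{d-1}\otimes\epsilon_x}(\gamma^g).
\]
Group the terms by cosets $gG'$. By Lemma \ref{sign}, the first two factors are constant on each coset. The balls defining $\sum'$ cut out finite sets that exhaust $G'/\K'$ and are stable under a fixed compact open subgroup of $G'$. So Lemma \ref{hc}, applied to $G'$, shows that the last factor sums to $\Theta_{\pi'}(\gamma^g)$.
\end{proof}

Write $w_i$ and $\epsilon^i_x$ for the functions attached to $(G^i,G^{i+1})$. Let $\pi_0^\epsilon$ be the depth-zero supercuspidal representation of $G^0$ induced from $\rho_0\otimes\prod_i\epsilon_x^i$. The valuation of the discriminant does not increase on passing from $G^{i+1}$ to $G^i$, so we may iterate the theorem.

\begin{cor}
If $\gamma$ is as in Theorem \ref{closed} and $\ord D_G(\gamma)<2r_0$, then
\[
|D_G(\gamma)|^{1/2}\Theta_\pi(\gamma)=\sum_{\substack{g\in G/G^0\\ \delta=\gamma^g\in G^0}}\ \prod_{i=0}^{d-1}w_i(\delta)\prod_{i=0}^d\phi_i(\delta)\;|D_{G^0}(\delta)|^{1/2}\,\Theta_{\pi_0^\epsilon}(\delta).
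\]
\end{cor}

Suppose that $\ord(\alpha(\gamma)-1)<r$ for every root $\alpha$. In the setting of \cite[Theorem 6.4]{AS}, the element $\gamma_{<r}$ is then regular, and so $\Theta_\pi(\gamma)=0$ unless $\gamma$ is conjugate into $G'$. One might expect this, and Theorem \ref{closed}, to hold for every $\gamma$ satisfying the condition on roots. Both fail, even when $G'/Z(G)$ is compact.

\begin{example}\label{wild}
Let $F=\ff((\varpi))$ with $p$ odd, and let $G$ be the multiplicative group of a central division algebra of index $2p$. Let $G'=G^0$ be the centralizer of an unramified quadratic subfield $F_2$. Let $\phi_0$ be the composite of the reduced norm $G'\to F_2^\times$ with a generic character of depth $r\ge1$. Take $d=1$, $\rho_0=1$, and $\phi_1=1$. Then $\pi$ is finite-dimensional and trivial on $G_{r+}$. The group $K_\sigma$ consists of the elements with valuation in $\frac1p\mathbb Z$, and has index $2$.

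Choose $\beta\in G'$ with $\beta^p=\varpi$. By the Skolem--Noether theorem, some $j\in G$ commutes with $\beta$ and acts non-trivially on $F_2$. Then $j\notin K_\sigma$. By \eqref{psi} and Lemma \ref{weil},
\[
\tr\pi(\beta)=2\theta_\sigma(\beta)=2\psi(\beta)\phi_0(\beta)\ne0.
\]

Conjugation by $\beta$ has order $p$ on the residue field of the division algebra. So there is a unit $u\in G'$ for which $\sum_{i=0}^{p-1}\beta^iu\beta^{-i}$ is a unit. Choose $m$ so that $c=uj\beta^m$ has valuation $r+\frac3{2p}$, and put $\gamma=\beta+c$. Then $\gamma\in\beta G_{r+}$, so $\tr\pi(\gamma)\ne0$.

Put $f(T)=T^p-\varpi$. The leading term of $f(\gamma)$ is $\sum_i\beta^ic\beta^{p-1-i}$, whose valuation is $v=r+1+\frac1{2p}$. Thus $F[\gamma]$ is totally ramified of degree $2p$. In particular, $\gamma$ is not conjugate into $G'$.

The minimal polynomial of $\gamma$ has the form $P=f^2-a-bf$, with $a$ and $b$ of degree less than $p$. The valuations of the elements $\gamma^i$ and $\gamma^if(\gamma)$, for $0\le i<p$, are distinct modulo $\mathbb Z$. Hence $\ord b(\gamma)>v$, and $a(\gamma)$ has valuation $2v=2r+2+\frac1p$, attained by its linear term. Since $f'=0$, it follows that $\ord P'(\gamma)=2r+2$. So $\gamma$ is regular semisimple.

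Every root $\gamma_i$ of $P$ satisfies $\ord(\gamma_i-\varpi^{1/p})=v/p$. Each of the $2p-1$ factors $\gamma_i-\gamma_k$ of $P'(\gamma_i)$ therefore has valuation at least $v/p$, and
\[
\ord(\gamma_i/\gamma_k-1)\le 2r+2-(2p-2)\frac vp-\frac1p=\frac{2r}p+\frac1{p^2}<r.
\]
Thus $\ord(\alpha(\gamma)-1)<r$ for every root $\alpha$, and no conjugate of $\gamma$ lies in $G'$, but $\Theta_\pi(\gamma)\neq0$.
\end{example}

\end{document}
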